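\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\YY}{\mathcal{Y}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{\sffamily\bfseries The $2$-class group of $\Q(\sqrt{dp})$ for almost all $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a squarefree integer $d$, consider the distribution of $2\Cl(\Q(\sqrt{dp}))[2^\infty]$ over the primes $p \leq X$. We prove unconditionally that its total variation distance to the Cohen--Lenstra--Gerth distribution tends to zero on average over $|d| \leq D$, when first $X$ and then $D$ tends to infinity.
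\end{abstract}

\section{Introduction}
Let $K$ be a quadratic field and let $\Cl(K)$ be its narrow class group. Genus theory gives the number of cyclic factors of $\Cl(K)[2^\infty]$, and the remaining information is contained in
\[
G(K) := 2\Cl(K)[2^\infty].
\]
Gerth \cite{Gerth2} extended the heuristics of Cohen and Lenstra \cite{CL} to this group. A finite abelian $2$-group $G$ is expected to occur with probability
\[
\mu_u(G) := \frac{1}{|G|^u \, |\mathrm{Aut}(G)|} \prod_{i = 1}^\infty \left(1 - 2^{-i - u}\right),
\]
where $u = 0$ for imaginary fields and $u = 1$ for real fields. Write $\rk_{2^k} A := \dim_{\FF_2} 2^{k - 1}A/2^kA$. After work of Gerth \cite{Gerth1}, the prediction for $\rk_4 \Cl(K)$ was confirmed by Fouvry and Kl\"uners \cite{FK}. Smith \cite{Smith2, Smith3} then proved the whole conjecture for the family of all imaginary quadratic fields.

Much less is known about the \emph{thin families} $\{\Q(\sqrt{dp})\}_p$, where $d$ is fixed and $p$ runs through the primes. Cohn and Lagarias \cite{CohnLag} conjectured that each $2^k$-rank in such a family is determined by the Frobenius of $p$ in a fixed \emph{governing field}, and hence takes each value with a natural density. R\'edei \cite{Redei} found these fields for the $4$-rank and Stevenhagen \cite{Ste} found them for the $8$-rank. Smith \cite{Smith1} made the latter explicit for most $d$.

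The $16$-rank required a different method. Using Vinogradov's sieve, Milovic \cite{Milovic} and Koymans and Milovic \cite{KM1} treated $\Q(\sqrt{-2p})$, Koymans \cite{Koymans} treated $\Q(\sqrt{-p})$, and Piccolo \cite{Piccolo} treated $\Q(\sqrt{-3p})$ for $p \equiv 1 \bmod 4$. Assuming a conjecture on short character sums, the $16$-rank of $\Q(\sqrt{-p})$ has no governing field \cite{KM2}. All of these papers start from a formula for the $16$-rank in terms of residue symbols, and they give no information about the $32$-rank. Smith's theorem concerns fields whose number of ramified primes tends to infinity, and for this reason his ideas are not expected in \cite{Koymans} to apply to thin families.

Here we determine the distribution of all the $2^k$-ranks in almost all thin families, real and imaginary. For a squarefree integer $d$ put $u(d) := 0$ if $d < 0$ and $u(d) := 1$ if $d > 0$, and define
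\[
\delta_X(d, G) := \frac{|\{p \leq X : p \nmid 2d, \ G(\Q(\sqrt{dp})) \cong G\}|}{\pi(X)}, \qquad \Delta_X(d) := \sum_G \left|\delta_X(d, G) - \mu_{u(d)}(G)\right|.
\]
The sum is over the isomorphism classes of finite abelian $2$-groups.

\begin{theorem}
\label{tMain}
We have
\[
\lim_{D \rightarrow \infty} \ \limsup_{X \rightarrow \infty} \ \frac{1}{D} \sum_{\substack{|d| \leq D \\ d \textup{ squarefree}}} \Delta_X(d) = 0.
\]
\end{theorem}

The absolute values are inside the sum over $d$, so there is no cancellation between different families. Moreover $X$ tends to infinity first, so the number of ramified primes stays bounded in the inner limit. Fatou's lemma and a diagonal argument give the two parts of the following corollary.

\begin{corollary}
\begin{enumerate}
\item[(i)] Let $\epsilon > 0$. For $100\%$ of the squarefree integers $d$ we have $\liminf_{X} \Delta_X(d) < \epsilon$. In particular, given $G$, for $100\%$ of $d$ the primes with $G(\Q(\sqrt{dp})) \cong G$ have positive upper density, and their natural density, if it exists, is within $\epsilon$ of $\mu_{u(d)}(G)$.
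\item[(ii)] Suppose that $D(X)$ tends to infinity sufficiently slowly. Then the limiting distribution of $G(\Q(\sqrt{dp}))$, over $p \leq X$ and squarefree $|d| \leq D(X)$ with $u(d) = u$, is $\mu_u$.
\end{enumerate}
\end{corollary}

Thus Gerth's conjecture holds in families that are larger than the primes by an arbitrarily slowly growing factor. We deduce Theorem \ref{tMain} from a bilinear estimate, which also shows that the primes may be replaced by any fixed subset of positive lower density. Put
\[
e_G(d, p) := \mathbf{1}_{G(\Q(\sqrt{dp})) \cong G} - \mu_{u(d)}(G).
\]

\begin{theorem}
\label{tBil}
For every finite abelian $2$-group $G$ we have
\[
\lim_{D \rightarrow \infty} \ \limsup_{X \rightarrow \infty} \ \frac{1}{D \pi(X)} \max_{\alpha, \beta} \Bigg|\sum_{\substack{|d| \leq D \\ d \textup{ squarefree}}} \ \sum_{\substack{p \leq X \\ p \nmid 2d}} \alpha_d \beta_p e_G(d, p)\Bigg| = 0,
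\]
where the maximum is over all $\alpha_d, \beta_p \in [-1, 1]$.
\end{theorem}

These theorems do not settle the conjecture for any single $d$, and the exceptional values of $d$ in Theorem \ref{tMain} may depend on $X$. In particular, we do not determine the density of the primes $p$ for which $32$ divides the class number of $\Q(\sqrt{-p})$.

The proof presents $G(K)$ by a matrix over $\Z_2$, which is read off from Frobenius elements written as words in generators of inertia. This construction goes back to Koch \cite{Koch}, and the matrix is a form of the arithmetic Alexander matrix of Morishita \cite{Morishita}. We split the matrix into a part governed by the Frobenius of $p$ and a remainder, which we never evaluate. When $d$ runs through a product set, the remainder has so few possibilities that a union bound disposes of all of them. The use of product sets, and of a concentration inequality against a small set of functions, is due to Smith \cite{Smith2}. In place of his reflection principles and additive-restrictive systems we use the freedom to lift the Frobenius of $p$ at random to a free product. The only input about $p$ is the qualitative Chebotarev density theorem.

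\section{Preliminaries}
\subsection{Matrices over $\Z_2$}
\label{ssMat}
Let $u \in \{0, 1\}$, let $M$ be a $(t + u) \times t$ matrix over $\Z_2$ and let $G(M)$ be the quotient of $\Z_2^t$ by the rows of $M$. For $k \geq 1$ define
\begin{align*}
A_k &:= \{a \in \FF_2^{t + u} : a \cdot (My/2^{k - 1}) \equiv 0 \bmod 2 \text{ whenever } My \equiv 0 \bmod 2^{k - 1}\}, \\
B_k &:= \{y \bmod 2 : y \in \Z_2^t, \ My \equiv 0 \bmod 2^k\}.
\end{align*}
These spaces decrease with $k$ and depend only on $M$ modulo $2^k$. Note that $A_1$ and $B_1$ are the left and right kernels of $M$ modulo $2$. For $a \in A_k$ and $b \in B_k$, choose a lift $y$ of $b$ with $My \equiv 0 \bmod 2^k$ and put
\[
\langle a, b \rangle_k := a \cdot (My/2^k) \in \FF_2.
\]
Bringing $M$ into diagonal form shows that this pairing is well-defined with right kernel $B_{k + 1}$, and that
\[
\dim B_k = \rk_{2^k} G(M), \qquad \dim A_k = \dim B_k + u.
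\]

If $M$ is Haar random, the law of $G(M)$ converges to $\mu_u$ as $t \rightarrow \infty$, see \cite{FW, Wood}. In that case $\langle \ , \ \rangle_k$ is a uniform pairing, conditionally on $M$ modulo $2^k$. Let $\lambda_u$ be the law of $\rk_2 G$ under $\mu_u$, and let $P_u(r, r')$ be the probability that a uniform $(r + u) \times r$ matrix over $\FF_2$ has a right kernel of dimension $r'$. It follows that
\begin{align}
\label{eMarkov}
\mu_u\left(\rk_{2^j} G = r_j \text{ for } 1 \leq j \leq k + 1\right) = \lambda_u(r_1) \prod_{j = 1}^k P_u(r_j, r_{j + 1}).
\end{align}
Let $I_w(r)$ be the number of linearly independent $w$-tuples in $\FF_2^r$. The expected number of surjections from $G$ to a finite abelian $2$-group $H$ is $|H|^{-u}$, see \cite{Wood}, so that
\begin{align}
\label{eMoments}
\sum_{r \geq 0} \lambda_u(r) I_w(r) = 2^{-uw}.
\end{align}

\subsection{Boxes}
For odd $n > 0$ put $n^\ast := (-1)^{(n - 1)/2} n$. Fix $\kappa \in \{1, -4, 8, -8\}$, and write $2^\ast := \kappa$ if $\kappa \neq 1$. Define
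\[
\DD(D) := \{\kappa n^\ast : 0 < n \leq D, \ n \text{ odd and squarefree}\}.
\]
If $d = \kappa n^\ast$ has prime divisors $\ell_1 < \ldots < \ell_t$, then $d = \ell_1^\ast \cdots \ell_t^\ast$. Using the Kronecker symbol, define elements of $\FF_2$ by
\[
(-1)^{e_j} = \mathrm{sign}(\ell_j^\ast), \qquad (-1)^{R_{ij}} = \left(\frac{\ell_j^\ast}{\ell_i}\right) \quad (i \neq j).
\]
For $i < j$, quadratic reciprocity reads
\begin{align}
\label{eRec}
R_{ji} = \begin{cases} e_j & \text{if } i = 1 \text{ and } \kappa = -4, \\ R_{ij} + e_i e_j & \text{otherwise.} \end{cases}
\end{align}

Put $\Lambda := \log \log D$, $y_1 := \exp(\Lambda^3)$ and $y_2 := \exp(\Lambda^{20})$. We cut $(y_1, \infty)$ into consecutive intervals of the form $(x, x + x/\log D]$. If $x \leq 2D$, such an interval contains $\gg x/(\log D)^2$ primes by the prime number theorem. A \emph{box} is a set
\[
\BB = \{\kappa (m q_1 \cdots q_s)^\ast : q_1 \in Q_1, \ldots, q_s \in Q_s\},
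\]
where $m$ is odd and squarefree with no prime factor above $y_1$, and $Q_1, \ldots, Q_s$ are the sets of primes in $s$ distinct intervals. Distinct boxes are disjoint.

We call an index $j \geq 2$ \emph{large} if $\ell_j$ belongs to an interval with left endpoint above $y_2$. The remaining indices $1, \ldots, t_0$ are \emph{small}. The numbers $t$ and $t_0$ depend only on the box.

\begin{lemma}
\label{lBox}
There is a collection of boxes in $\DD(2D)$, called good boxes, that covers all but $o(D)$ elements of $\DD(D)$ and has the following properties.
\begin{enumerate}
\item[(i)] For each good box we have $\Lambda/2 \leq t \leq 2\Lambda$, $t_0 \leq \sqrt{\Lambda}$ and $|Q_i| \geq y_1^{1/2}$ for all $i$.
\item[(ii)] Let $d$ be uniform in a good box. Let $\xi$ be the vector of the $e_j$ and $R_{ij}$ with $j$ large and $i < j$, and let $\zeta$ be the vector of the $e_j$ and $R_{ij}$ with $i, j$ small. Then $(\xi, \zeta)$ has total variation distance $o(1)$ to $(\xi', \zeta)$, where $\xi'$ is uniform and independent of $\zeta$. This is uniform in the box.
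\end{enumerate}
\end{lemma}

\begin{proof}
The argument is in the spirit of \cite{HB, FK, Smith2}. By Page's theorem \cite[Ch.~14]{Davenport}, there is $c > 0$ such that at most one real primitive character of conductor at most $\exp(\Lambda^4)$ has a real zero exceeding $1 - c/\Lambda^4$. If it exists, let $f$ be the odd part of its conductor. Then $f \rightarrow \infty$ as $D \rightarrow \infty$, and we discard the $o(D)$ integers $n \leq D$ divisible by $f$.

We also discard the $O(D\Lambda/\log D)$ integers with two prime factors in the same interval. By the theorem of Hardy and Ramanujan, only $o(D)$ integers have $t \notin [\Lambda/2, 2\Lambda]$. The mean of $t_0$ is $O(\log \Lambda)$, so only $o(D)$ integers have $t_0 > \sqrt{\Lambda}$. The good boxes are those that contain one of the remaining integers. They lie in $\DD(2D)$ and satisfy (i). Furthermore $f \nmid m$ and $8m \leq \exp(\Lambda^4)$.

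The pair $(\xi, \zeta)$ has at most $t^2 \leq 4\Lambda^2$ coordinates. For (ii) it is therefore enough to show that the product of a non-trivial character of $\xi$ and any character of $\zeta$ has mean $O(\exp(-\Lambda^3/4))$.

Suppose first that the character of $\xi$ involves some $R_{ij}$ with $\ell_i > y_1$. After fixing the other primes, the product has the shape $a(\ell_i) b(\ell_j) (\ell_i/\ell_j)$ with $|a|, |b| \leq 1$. We then apply the bound
\[
\sum_{m_1 \leq M_1} \sum_{m_2 \leq M_2} a(m_1) b(m_2) \left(\frac{m_1}{m_2}\right) \ll_\epsilon M_1M_2 \left(M_1^{-\frac{1}{2} + \epsilon} + M_2^{-\frac{1}{2} + \epsilon}\right)
\]
for sums over odd squarefree integers \cite[Lemma 15]{FK}. It shows that the mean is $\ll (\log D)^4 y_1^{-1/3}$.

In the remaining case there is a large $j$ such that the product, as a function of $\ell_j$, is up to sign a non-principal real character $\chi$ modulo $8m$. Its $L$-function has no real zero exceeding $1 - c/\Lambda^4$. Hence $\sum_{q \leq x} \chi(q) \ll x \exp(-\Lambda^9)$ for $x \geq y_2$, where $q$ runs over primes \cite[Ch.~20]{Davenport}. This is again sufficient.
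\end{proof}

\section{The reduction}
\label{sRed}
To obtain Theorem \ref{tMain} from Theorem \ref{tBil}, take $\beta_p = 1$ and let $\alpha_d$ be the sign of $\delta_X(d, G) - \mu_{u(d)}(G)$. This handles each $G$ separately. Finitely many $G$ carry all but $\epsilon$ of the mass of $\mu_0$ and $\mu_1$, and $\sum_G \delta_X(d, G) \leq 1$, so Theorem \ref{tMain} follows.

We turn to Theorem \ref{tBil}. From now on $p$ runs through the primes in a fixed odd class modulo $4$. Then each squarefree integer $d_0$ with $|d_0| \leq D$ determines a value of $\kappa$ and an element $d \in \DD(D)$ with $\Q(\sqrt{d_0 p}) = \Q(\sqrt{dp^\ast})$, and $d$ determines $d_0$. So we may fix $\kappa$ and work with the fields $\Q(\sqrt{dp^\ast})$ for $d \in \DD(D)$. Their signature $u$ depends only on $d$, through $e_1 + \ldots + e_t$. Put
\[
r_k(d, p) := \rk_{2^k} G\left(\Q(\sqrt{dp^\ast})\right).
\]

We say that a bounded real function $f(d, p)$ is \emph{negligible} if
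\[
\limsup_{X \rightarrow \infty} \frac{1}{\pi(X)} \sum_{2D < p \leq X} \Bigg|\sum_{d \in \DD(D)} \alpha_d f(d, p)\Bigg| = o(D)
\]
as $D \rightarrow \infty$, uniformly in $\alpha_d \in [-1, 1]$. By convexity it suffices to consider the finitely many choices $\alpha_d = \pm 1$, so we may equally well allow $\alpha$ to depend on $X$. Negligible functions are closed under addition and under multiplication by bounded functions of $d$. We set $\alpha_d := 0$ outside $\DD(D)$. By Lemma \ref{lBox} we may then replace $\DD(D)$ by the union of the good boxes.

\begin{prop}
\label{pFour}
For every $r \geq 0$ the function $\mathbf{1}_{r_1(d, p) = r} - \lambda_u(r)$ is negligible.
\end{prop}

\begin{prop}
\label{pHigh}
For all $k \geq 1$ and $r_1, \ldots, r_{k + 1} \geq 0$ the function
\[
\mathbf{1}_{r_j(d, p) = r_j \textup{ for } 1 \leq j \leq k} \cdot \left(\mathbf{1}_{r_{k + 1}(d, p) = r_{k + 1}} - P_u(r_k, r_{k + 1})\right)
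\]
is negligible.
\end{prop}

A group killed by $2^k$ is characterized among finite abelian $2$-groups by its $2^j$-ranks for $j \leq k + 1$. Hence Theorem \ref{tBil} follows from these two propositions, equation (\ref{eMarkov}) and a telescoping sum. We construct a matrix for $G(\Q(\sqrt{dp^\ast}))$ in Section \ref{sDef}, and we prove the propositions in Sections \ref{sFour} and \ref{sHigh}.

\section{Definition of the matrix}
\label{sDef}
Let $T$ be a finite set of primes, with $2 \notin T$ if $\kappa = 1$. Put $E_T := \Q(\sqrt{\ell^\ast} : \ell \in T)$. Let $\Omega_T$ be the maximal pro-$2$ extension of $E_T$ that is unramified at all finite places, and put $\Gamma_T := \Gal(\Omega_T/\Q)$.

For each $\ell \in T$ choose a decomposition group at $\ell$ in $G_\Q$. In it choose a Frobenius lift $\sigma_\ell$ and an inertia element $\tau_\ell$ that moves $\sqrt{\ell^\ast}$. Let $\sigma_\infty$ be a complex conjugation. The map from the decomposition group to $\Gamma_T$ factors through
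\begin{align}
\label{eLocal}
\Gal\left(\Q_\ell^{\mathrm{ur}}(\sqrt{\ell^\ast})/\Q_\ell\right) = \langle \tau_\ell \rangle \times \overline{\langle \sigma_\ell \rangle} \cong \Z/2 \times \widehat{\Z}.
\end{align}
Every quadratic field ramifies at a finite prime, so the $\tau_\ell$ generate the pro-$2$ group $\Gamma_T$.

Let $F_T$ be the free pro-$2$ product of groups $\langle x_\ell \rangle$ of order $2$, for $\ell \in T$. It surjects onto $\Gamma_T$ by $x_\ell \mapsto \tau_\ell$. For $\ell \in T \cup \{\infty\}$ choose any lift $s_\ell \in F_T$ of $\sigma_\ell$.

Let $U \subseteq T$ be non-empty and let $K$ be the quadratic field of discriminant $\prod_{\ell \in U} \ell^\ast$. For $y \in \Z_2^U$ define a continuous homomorphism
\[
\rho_y = (c_y, \chi) : F_T \rightarrow \Z_2 \rtimes \{\pm 1\}, \qquad \rho_y(x_\ell) := \begin{cases} (y_\ell, -1) & \text{if } \ell \in U, \\ (0, 1) & \text{otherwise.} \end{cases}
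\]
On a finite word it is given by
\begin{align}
\label{eFox}
c_y(x_{j_1} \cdots x_{j_n}) = \sum_{i \, : \, j_i \in U} \chi(x_{j_1} \cdots x_{j_{i - 1}}) \, y_{j_i}.
\end{align}
We introduce the $\Z_2$-linear forms
\begin{align}
\label{eL}
L_\ell(y) := c_y(s_\ell) - \frac{1 - \chi(s_\ell)}{2} \, y_\ell \quad (\ell \in U), \qquad L_\infty(y) := c_y(s_\infty).
\end{align}

\begin{lemma}
\label{lFactor}
Let $k \geq 0$. The reduction of $\rho_y$ modulo $2^k$ factors through $\Gamma_T$ if and only if $2L_\ell(y) \equiv 0 \bmod 2^k$ for all $\ell \in U$.
\end{lemma}

\begin{proof}
The congruence at $\ell$ says that $\rho_y(x_\ell)$ and $\rho_y(s_\ell)$ commute modulo $2^k$. It is therefore necessary by (\ref{eLocal}).

For the converse we use induction and the lifting argument of Scholz and Reichardt. If $k = 0$, the reduction is the character of $K$. For $k \geq 1$, the reduction modulo $2^{k - 1}$ gives a homomorphism $\bar{\rho}$ on $G_\Q$, which we want to lift along the central extension
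\[
\Z/2^k \rtimes \{\pm 1\} \rightarrow \Z/2^{k - 1} \rtimes \{\pm 1\}.
\]
At a prime outside $U$ there is an unramified local lift. At $\ell \in U$ there is a local lift defined on the group (\ref{eLocal}) by $\tau_\ell \mapsto \rho_y(x_\ell)$ and $\sigma_\ell \mapsto \rho_y(s_\ell)$. So the obstruction in $H^2(G_\Q, \Z/2) = \mathrm{Br}(\Q)[2]$ vanishes at every finite place, and hence is zero.

A global lift differs from each local lift by a local character of order at most $2$, which is unramified at almost all primes. Since $G_\Q^{\mathrm{ab}}$ is the product of its inertia groups, we can twist the global lift so that it agrees with the local lifts on inertia. It then factors through $\Gamma_T$ and sends each $\tau_\ell$ to $\rho_y(x_\ell)$ modulo $2^k$.
\end{proof}

Now let $K = \Q(\sqrt{dp^\ast})$, so that $U = \{\ell_1, \ldots, \ell_t, p\}$. We always impose $y_p = 0$ and regard $y$ as an element of $\Z_2^t$. Let $\widetilde{M}(d, p)$ be the matrix of the forms (\ref{eL}), with rows indexed by $1, \ldots, t, p, \infty$. Let $M(d, p)$ be the $(t + u) \times t$ matrix obtained by deleting row $p$, and also row $\infty$ if $u = 0$.

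Write $K = \Q(\sqrt{n})$ with $n$ squarefree. Let $\nu$ be the indicator vector of the rows belonging to the primes dividing $n$, together with row $\infty$ if $u = 1$.

\begin{lemma}
\label{lMatrix}
\begin{enumerate}
\item[(i)] Let $k \geq 0$. We have $M(d, p)y \equiv 0 \bmod 2^k$ if and only if $L_\ell(y) \equiv 0 \bmod 2^k$ for all $\ell \in U$. In that case $\nu \cdot \widetilde{M}(d, p) y \equiv 0 \bmod 2^{k + 1}$.
\item[(ii)] We have $G(M(d, p)) \cong G(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $L_\ell(y) \equiv 0 \bmod 2^k$ for all $\ell \in U$. By Lemma \ref{lFactor}, $c_y$ induces a character $\psi : G_K \rightarrow \Z/2^{k + 1}$, which is unramified at all finite places. The Frobenius at the prime of $K$ above $\ell \in U$ is whichever of $\sigma_\ell$ and $\sigma_\ell \tau_\ell$ fixes $K$. In both cases $\psi$ sends it to $L_\ell(y)$.

The Artin symbol of the ideal $(\sqrt{n})$ in the narrow Hilbert class field is trivial if $u = 0$ and is complex conjugation if $u = 1$. Therefore
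\begin{align}
\label{eNull}
\sum_{\ell \mid n} L_\ell(y) \equiv u L_\infty(y) \bmod 2^{k + 1}.
\end{align}
This gives $M(d, p)y \equiv 0 \bmod 2^k$ and the last assertion of (i). Conversely, suppose that $M(d, p) y \equiv 0 \bmod 2^k$. If $L_p(y) \equiv 0 \bmod 2^j$ with $j < k$, then (\ref{eNull}) with $j$ in place of $k$ gives $L_p(y) \equiv 0 \bmod 2^{j + 1}$. This proves (i).

The narrow Hilbert class field has Galois group $\Cl(K) \rtimes \langle \tau_p \rangle$ over $\Q$, with $\tau_p$ acting by inversion. So each character $\Cl(K) \rightarrow \Z/2^{k + 1}$ comes from exactly one $y$ modulo $2^{k + 1}$ with $y_p = 0$. By Lemma \ref{lFactor} and (i) we get
\[
\mathrm{Hom}(\Cl(K), \Z/2^{k + 1}) \cong \{y \in (\Z/2^{k + 1})^t : 2M(d, p)y = 0\}
\]
for all $k$. Hence $\Cl(K)[2^\infty] \cong G(2M(d, p))$, which implies (ii).
\end{proof}

The parity of the number of letters $x_{\ell}$ in a word records its action on $\sqrt{\ell^\ast}$. So (\ref{eFox}) shows that $M(d, p)$ reduces modulo $2$ to the classical R\'edei matrix. Its entries off the diagonal are the $R_{ij}$, its row $\infty$ is $e = (e_1, \ldots, e_t)$, and its diagonal is
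\begin{align}
\label{eDiag}
R_{ii} = v_{\ell_i} + \sum_{j \neq i} R_{ij}, \qquad \text{where } (-1)^{v_\ell} = \left(\frac{p^\ast}{\ell}\right).
\end{align}
We denote this reduction by $N(d, v)$. By Dirichlet's theorem, the vector $v = (v_\ell)_{\ell \leq 2D}$ is equidistributed as $p$ varies.

\section{The $4$-rank}
\label{sFour}
Lemma \ref{lBox} and equation (\ref{eDiag}) lead to the following random model. Let $t \rightarrow \infty$ and $1 \leq t_0 \leq \sqrt{2t}$, and call the indices above $t_0$ large. The $e_j$ and $R_{ij}$ with $i, j \leq t_0$ are arbitrary constants. The $e_j$ and $R_{ij}$ with $j$ large and $i \leq j$ are independent and uniform, and the remaining entries of $R$ are given by (\ref{eRec}).

Let $R'$ agree with $R$ off the diagonal. Its diagonal entries are arbitrary constants at small indices and new independent uniform variables at large indices. We condition on the value of $e_1 + \ldots + e_t$. Finally, let $N$ and $N'$ be $R$ and $R'$, with the row $e$ added if $u = 1$.

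A vector in $\FF_2^t$ is \emph{$\delta$-balanced} if its weight is within $\delta t$ of $t/2$. We call $N$ \emph{$\delta$-generic} if $a + b$ is $\delta$-balanced whenever $a$ is in the left kernel, $b$ is in the right kernel and $(a, b) \neq (0, 0)$. Here and below, the coordinate $a_\infty$ is ignored when we form $a + b$ or speak of balance. We shall use the following consequence of Fourier inversion:
\begin{align}
\label{ePattern}
\begin{minipage}{0.85\textwidth}
if all non-trivial linear combinations of $w$ vectors are $\delta$-balanced, then each pattern in $\FF_2^w$ occurs at no fewer than $(2^{-w} - 2\delta)t$ indices.
\end{minipage}
\end{align}

We shall also use one observation about the model repeatedly. Take a set of positions $(i, j)$ with $i \neq j$ and $j \neq 1$, each having a large index, and no two of them transposes of each other. Given $e$ and all entries outside these positions and their transposes, the entries in these positions are independent and uniform. We refer to this as \emph{exposing} the positions.

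\begin{lemma}
\label{lGeneric}
Fix $0 < \delta < 1/10$. With probability $1 - o(1)$, the matrix $N$ is $\delta$-generic and $b + b'$ is $\delta$-balanced for all non-zero $(b, b') \in \ker N \times \ker N'$.
\end{lemma}

\begin{proof}
The number of unbalanced vectors is $O(2^{t - ct})$ for some $c = c(\delta) > 0$.

A given $b \neq 0$ lies in $\ker N$ with probability at most $2^{-t + O(t_0)}$. Indeed, if $b_j = 1$ for some $j \neq 1$, we expose $(i, j)$ for all large $i \neq j$. Otherwise the first column must vanish, which has probability at most $2^{1 - t + t_0}$. The same bound holds for a left kernel vector $a \neq 0$. If $a_i = 1$ for some $i \neq \infty$, we expose $(i, j)$ for all large $j \neq i$, and otherwise $e$ must vanish. Hence, with probability $1 - o(1)$, all non-zero kernel vectors of $N$ and $N'$ are balanced. It remains to exclude pairs of balanced vectors with unbalanced sum.

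Suppose first that the two vectors differ at a large index. Then their restrictions to some two large indices $j_1, j_2$ are linearly independent. We expose $(i, j_1)$ and $(i, j_2)$ for all other large $i$. For a pair $(b, b')$ we use the $i$-th row equations of $N$ and $N'$. For a pair $(a, b)$ we use the $i$-th row equation and the $i$-th column equation, together with (\ref{eRec}). In both cases the probability is at most $2^{-2t + O(t_0)}$, and there are only $O(2^{2t - ct})$ pairs.

There remain $2^{t + O(t_0)}$ pairs that agree at all large indices. For such a pair $(b, b')$, the equation $N'b' = 0$ prescribes $R'_{ii}$ for at least $t/3$ large $i$, once $R$ is given. So the probability is at most $2^{-4t/3 + O(t_0)}$, which suffices.

For such a pair $(a, b)$, we add the $i$-th row equation and the $i$-th column equation for large $i$. By (\ref{eRec}) the result has the shape
\begin{align}
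\label{eSum}
\sum_{j \leq t_0} c_j R_{ji} + e_i (c_0 + E + b_i) = 0, \qquad E := \sum_{j > t_0} e_j b_j,
\end{align}
with constants $c_0, \ldots, c_{t_0}$ that do not depend on $i$. If $c_j \neq 0$ for some $j \geq 1$, the equations (\ref{eSum}) hold with probability $2^{-t + t_0}$. Otherwise, for each value of $E$, they force $e_i = 0$ at a prescribed set of at least $t/3$ large indices. So in any case they hold with probability $O(2^{-t/3})$. They do not involve the entries with two large indices. Exposing a large column $j$ with $b_j = 1$, we again get the bound $2^{-4t/3 + O(t_0)}$.
\end{proof}

\begin{lemma}
\label{lBounded}
For each $w \geq 0$ we have $\EE \, |\ker R|^w \ll_w 1$.
\end{lemma}

\begin{proof}
The kernel vectors with first coordinate zero form a subspace of codimension at most $1$. So it suffices to count the tuples $\beta_1, \ldots, \beta_t \in \FF_2^w$ with $\beta_1 = 0$ and $\sum_j R_{ij} \beta_j = 0$ for all $i$. Fix the span $W_0$ of the $\beta_j$ with $j$ large and the span $W_1$ of all the $\beta_j$, and call their dimensions $w_0 \leq w_1$. There are at most $2^{w_0(t - t_0) + w_1 t_0}$ tuples with these spans.

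Choose a set $J_0$ of large indices giving a basis of $W_0$, and extend it to a set $J$ giving a basis of $W_1$. For $i \notin J$, expose $(i, j)$ for $j \in J$ if $i$ is large, and for $j \in J_0$ if $i$ is small. The equations then hold with probability $\ll_w 2^{-w_1(t - t_0) - w_0 t_0}$. The total contribution is $\ll_w 2^{-(w_1 - w_0)(t - 2t_0)} \leq 1$.
\end{proof}

\begin{lemma}
\label{lJoint}
The law of $(\dim \ker N, \dim \ker N')$ converges to $\lambda_u \times \lambda_u$, uniformly in the constants of the model.
\end{lemma}

\begin{proof}
Fix $w, w' \geq 0$ and put $W := \FF_2^w \oplus \FF_2^{w'}$. We view $w + w'$ vectors in $\FF_2^t$ as a tuple $\beta \in W^t$. Call $\beta$ a \emph{solution} if the first $w$ vectors lie in $\ker N$ and the others lie in $\ker N'$. Call $\beta$ \emph{full} if every element of $W$ equals $\beta_j$ for some large $j$. We claim that a full $\beta$ is a solution with probability exactly $|W|^{-t - u}$.

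Detect the equations with dual variables $\alpha_i \in W$, one for each row, and detect the condition on $e_1 + \ldots + e_t$ with $\gamma \in \FF_2$. Put $\alpha_\infty := 0$ if $u = 0$. We must show that the resulting character has mean zero in the unconditioned model, unless all $\alpha_i$ and $\gamma$ vanish. So suppose that its mean is not zero.

Averaging over the diagonals gives $\alpha_j \cdot \beta_j = 0$ for large $j$. Averaging over $R_{ij}$ gives
\begin{align}
\label{eSym}
\alpha_i \cdot \beta_j = \alpha_j \cdot \beta_i \qquad (1 \leq i \leq t, \ j \text{ large}).
\end{align}
The only exception is $i = 1$ when $\kappa = -4$, where we get $\alpha_1 \cdot \beta_j = 0$ and hence $\alpha_1 = 0$. Away from this exception, (\ref{eSym}) shows that every linear relation among the $\beta_i$ also holds among the $\alpha_i$. Hence $\alpha_i = A\beta_i$ for a linear map $A$, and $Ax \cdot x = 0$ for all $x \in W$.

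By (\ref{eRec}) the exponent of our character is now, up to a constant, equal to
\[
\sum_{t_0 < i < j} (A\beta_i \cdot \beta_j) e_i e_j + \sum_{j > t_0} (z \cdot \beta_j + \gamma) e_j
\]
for some $z \in W$, with $z = \alpha_\infty$ if $A = 0$. Averaging over an $e_j$ with $\beta_j = 0$ shows that $\gamma = 0$. If $A \neq 0$, choose large $i, j, l$ with $A\beta_i \cdot \beta_j = 1$ and $\beta_l = \beta_i + \beta_j$. Adding $1$ to each of $e_i$, $e_j$ and $e_l$ changes the exponent by $1$, so the mean is zero. Hence $A = 0$, and then also $\alpha_\infty = 0$. This proves the claim.

Let $Y_0$ be the number of full solutions and put $Y := I_w(\dim \ker N) I_{w'}(\dim \ker N')$. Almost all tuples are full, so $\EE Y_0 = |W|^{-u} + o(1)$. We have $Y_0 \leq Y$, and equality holds with probability $1 - o(1)$ by Lemma \ref{lGeneric} and (\ref{ePattern}). Lemma \ref{lBounded} gives $\EE Y^2 \ll 1$. We conclude that $\EE Y = 2^{-u(w + w')} + o(1)$.

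By Lemma \ref{lBounded} the laws in question are tight, and every limit point has these mixed moments. So does $\lambda_u \times \lambda_u$, by (\ref{eMoments}). The moments determine the law. Indeed, in terms of Gaussian binomial coefficients we have
\[
\mathbf{1}_{r = j} = \sum_{w \geq j} (-1)^{w - j} \, 2^{\binom{w - j}{2}} \binom{w}{j}_{\!2} \frac{I_w(r)}{|\mathrm{GL}_w(\FF_2)|},
\]
and the coefficient of $I_w(r)$ is $O(2^{-w^2/2 + jw})$. So we may take expectations term by term in both variables.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pFour}]
Put $h(d, v) := \mathbf{1}_{\dim \ker N(d, v) = r} - \lambda_u(r)$ and let $\BB$ be a good box. Fix $v_\ell$ for $\ell \leq y_1$, let the other $v_\ell$ be uniform, and put $H(d) := \EE_v h(d, v)$. If $d$ and $d'$ have no common prime factor above $y_1$, then $h(d, v)$ and $h(d', v)$ are independent. This applies to all but a proportion $ty_1^{-1/2}$ of the pairs in $\BB^2$. Therefore
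\[
\EE_v \Bigg|\frac{1}{|\BB|} \sum_{d \in \BB} \alpha_d h(d, v)\Bigg|^2 \leq \frac{1}{|\BB|} \sum_{d \in \BB} H(d)^2 + o(1).
\]
We have $H(d)^2 = \EE_{v, v'} h(d, v) h(d, v')$ with $v'$ an independent copy of $v$. By Lemma \ref{lBox}(ii) we may replace $(N(d, v), N(d, v'))$ by a mixture of the models above, at the cost of $o(1)$. Lemma \ref{lJoint} then shows that the right-hand side is $o(1)$. Summing over the good boxes completes the proof.
\end{proof}

In the same way, Lemmas \ref{lBox} and \ref{lGeneric} have the following consequence.

\begin{lemma}
\label{lMostGeneric}
Fix $0 < \delta < 1/10$. If $d$ is uniform in a good box and $v$ is uniform, then $N(d, v)$ is $\delta$-generic with probability $1 - o(1)$.
\end{lemma}

\section{The higher ranks}
\label{sHigh}
In this section we prove Proposition \ref{pHigh}. Fix $k \geq 1$. Let $S$ be the set of primes up to $2D$, without $2$ if $\kappa = 1$. We begin by choosing the words of Section \ref{sDef} in a way that separates the influence of $p$.

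For $\ell \in S \cup \{\infty\}$ fix a lift $s_\ell^0 \in F_S$ of $\sigma_\ell \in \Gamma_S$. Now let $p > 2D$, and let $g \in F_S$ be \emph{any} element whose image in $\Gamma_S$ is a Frobenius at $p$. Choose the decomposition group at $p$ so that this image is $\sigma_p$. Write $s \mapsto s^0$ for the map $F_{S \cup \{p\}} \rightarrow F_S$ that kills $x_p$.

The field $\Omega_S$ is the largest subfield of $\Omega_{S \cup \{p\}}$ that is unramified at $p$. So the kernel of $s \mapsto s^0$ surjects onto the kernel of $\Gamma_{S \cup \{p\}} \rightarrow \Gamma_S$. Hence we can choose lifts $s_\ell \in F_{S \cup \{p\}}$ of the $\sigma_\ell$ that map to the given $s_\ell^0$ for $\ell \neq p$, and to $s_p^0 := g$ for $\ell = p$. We use these lifts to define $\widetilde{M}(d, p)$ for all $d \in \DD(2D)$ at once.

Let $\widetilde{M}^0(d, g)$ be the matrix given by (\ref{eL}) with $s_\ell^0$ in place of $s_\ell$, and write
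\[
\widetilde{M}(d, p) = \widetilde{M}^0(d, g) + Z(d).
\]
The first term depends only on $d$ and $g$. Its row $p$ is $y \mapsto c_y(g)$, and its other rows do not depend on $g$.

Take a good box and an ordered tuple $I = (i_0, \ldots, i_k)$ of distinct large indices. A \emph{grid} of type $I$ is a subset $\YY$ of the box obtained by fixing $\ell_i$ for all $i \notin I$. It is a product set with coordinates $q_a := \ell_{i_a}$ for $0 \leq a \leq k$.

We call a function on $\YY$ \emph{degenerate} if it is a sum of $k + 1$ functions, the $a$-th of which does not depend on $q_a$. A \emph{degenerate array} is a matrix of degenerate functions, with rows $1, \ldots, t, p, \infty$ and columns $1, \ldots, t$, taking values in $\Z/2^k$ in the rows $i \in I$ and in $\Z/2^{k + 1}$ in the other rows. By Lemma \ref{lBox}(i), the number $\mathcal{N}$ of degenerate arrays satisfies
\begin{align}
\label{eCount}
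\log (2\mathcal{N}) \ll_k t^2 \, |\YY| \, y_1^{-1/2}.
\end{align}

\begin{lemma}
\label{lDegenerate}
On every grid, $Z$ reduces to a degenerate array.
\end{lemma}

\begin{proof}
By continuity we may assume that the $s_\ell$ are finite words. For a word $w$, let $\theta_\ell(w) \in \{0, 1\}$ be the parity of the number of letters $x_\ell$. Then
\[
\chi(w) - \chi(w^0) = \pm 2 \theta_p(w) \prod_{a = 0}^k \left(1 - 2\theta_{q_a}(w)\right),
\]
where the sign depends only on $w$ and the fixed primes. For fixed $w$ this is a sum over the subsets $J \subseteq \{0, \ldots, k\}$. The term belonging to $J$ is divisible by $2^{|J| + 1}$ and depends only on the $q_a$ with $a \in J$.

By (\ref{eFox}) and (\ref{eL}), the entry $Z_{ij}$ is the sum of these differences over the prefixes $w$ of the word of row $i$ that are followed by the letter $x_{\ell_j}$. If $i = j$, we must add half of the difference for the whole word. The words that occur depend only on the places belonging to row $i$ and column $j$.

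If $i \notin I$, we work modulo $2^{k + 1}$. The surviving terms from the prefixes have $|J| \leq k - 1$, and they may depend on one more coordinate through $j$. The surviving terms from the half difference have $|J| \leq k$ and depend on no other coordinate.

If $i \in I$, we work modulo $2^k$. Both bounds on $|J|$ drop by one, and there is one more coordinate through $i$. In all cases each term depends on at most $k$ of the $k + 1$ coordinates.
\end{proof}

The next lemma lets us change $\widetilde{M}^0(d, g)$ at a single point of the grid. For $d \in \YY$ with coordinates $q_0, \ldots, q_k$ put
\[
h_d := [x_{q_k}, [x_{q_{k - 1}}, \ldots, [x_{q_2}, (x_{q_0} x_{q_1})^2] \ldots ]] \in F_S,
\]
which is to be read as $(x_{q_0} x_{q_1})^2$ if $k = 1$.

\begin{lemma}
\label{lFlip}
Let $d, d' \in \YY$. Replacing $g$ by $h_d g$ does not change $\widetilde{M}^0(d', g)$ if $d' \neq d$. It adds the form $\pm 2^k(y_{i_0} - y_{i_1})$ to row $p$ of $\widetilde{M}^0(d, g)$.
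\end{lemma}

\begin{proof}
If $d' \neq d$, then some $q_a$ does not divide $d'$. The homomorphism $\rho_y$ attached to $d'$ kills $x_{q_a}$, and therefore kills $h_d$. The homomorphism attached to $d$ sends $(x_{q_0}x_{q_1})^2$ to $(2(y_{i_0} - y_{i_1}), 1)$. Each of the $k - 1$ commutators multiplies the first coordinate by $\pm 2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pHigh}]
We may fix $u$ and assume that $\alpha_d$ is supported on the $d$ with this signature. Put $\delta := 2^{-r_1 - 4}$. Call a $(t + u) \times t$ matrix $\overline{M}$ over $\Z/2^k$ \emph{admissible} if $\dim B_j = r_j$ for $1 \leq j \leq k$ and its reduction modulo $2$ is $\delta$-generic. By Lemmas \ref{lMatrix}(ii) and \ref{lMostGeneric}, we may replace the first factor in the proposition by the condition that $M(d, p)$ is admissible modulo $2^k$.

For each admissible $\overline{M}$ fix bases of $A_k$ and $B_k$. The second factor in the proposition is then a function of the matrix of $\langle \ , \ \rangle_k$, and it has mean zero over all $(r_k + u) \times r_k$ matrices. So it is a linear combination of non-trivial characters, and it suffices to treat one of them. This character has the shape
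\begin{align}
\label{eChar}
(-1)^{\langle a_1, b_1 \rangle_k + \ldots + \langle a_n, b_n \rangle_k}, \qquad 1 \leq n \leq r_1,
\end{align}
with linearly independent $a_1, \ldots, a_n \in A_k$ and linearly independent $b_1, \ldots, b_n \in B_k$.

We choose these vectors, and lifts $y^{(j)} \in \Z_2^t$ of the $b_j$ with $\overline{M} y^{(j)} = 0$, as functions of $\overline{M}$ alone. By genericity and (\ref{ePattern}), every pattern of the vectors $a_1, \ldots, a_n, b_1$ occurs at more than $t_0 + k$ indices once $D$ is large. So we can also choose, as a function of $\overline{M}$, a tuple $I(\overline{M}) = (i_0, \ldots, i_k)$ of distinct large indices such that
\begin{itemize}
\item $a_1$ equals $1$ and $a_2, \ldots, a_n$ equal $0$ at each of $i_0, \ldots, i_k$;
\item $b_1$ equals $1$ at $i_0$ and $0$ at $i_1$.
\end{itemize}

Extend the $a_j$ by zero to all rows of $\widetilde{M}(d, p)$. Put $a_1' := a_1 + \nu \bmod 2$ and $a_j' := a_j$ for $j \geq 2$, viewed as vectors with entries $0$ and $1$. Then all the $a_j'$ vanish on $I(\overline{M})$, and $a_1'$ is the only one that is non-zero in row $p$. By Lemma \ref{lMatrix}(i), the character (\ref{eChar}) equals $\Psi(\widetilde{M}(d, p))$, where
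\[
\Psi(\widetilde{M}) := \exp\Bigg(\frac{2\pi \sqrt{-1}}{2^{k + 1}} \sum_{j = 1}^n a_j' \cdot \widetilde{M} y^{(j)}\Bigg).
\]

For an arbitrary matrix $\widetilde{M}$ with rows $1, \ldots, t, p, \infty$, let $\overline{M}$ be its reduction modulo $2^k$ with row $p$ deleted, and also row $\infty$ if $u = 0$. For a tuple $I$ define
\[
\Psi_I(\widetilde{M}) := \begin{cases} \Psi(\widetilde{M}) & \text{if } \overline{M} \text{ is admissible and } I(\overline{M}) = I, \\ 0 & \text{otherwise.} \end{cases}
\]
This depends only on the rows in $I$ modulo $2^k$ and on the other rows modulo $2^{k + 1}$. So for a grid $\YY$ of type $I$, a degenerate array $Z$ on $\YY$ and any $g \in F_S$, we may define
\[
\Sigma(\YY, Z, g) := \sum_{d \in \YY} \alpha_d \Psi_I\left(\widetilde{M}^0(d, g) + Z(d)\right), \qquad \Phi(g) := \sum_{(I, \YY)} \max_Z |\Sigma(\YY, Z, g)|.
\]
The last sum is over all types and all grids in all good boxes. By Lemma \ref{lDegenerate}, the sum over $d$ that we have to estimate for a prime $p$ is at most $\Phi(g)$ in absolute value. This holds for every $g$ that lifts a Frobenius at $p$.

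We now bound the mean of $\Phi$ for the Haar probability measure on $F_S$. Fix $(I, \YY)$, take independent uniform $\omega_d \in \{0, 1\}$ for $d \in \YY$, and put $h^\omega := \prod_d h_d^{\omega_d}$ in some fixed order. The matrix $\overline{M}$ attached to $\widetilde{M}^0(d, g) + Z(d)$ does not depend on $g$. If $I(\overline{M}) = I$, then $y^{(1)}_{i_0} - y^{(1)}_{i_1}$ is odd. Hence Lemma \ref{lFlip} gives
\[
\Sigma(\YY, Z, h^\omega g) = \sum_{d \in \YY} (-1)^{\omega_d} \alpha_d \Psi_I\left(\widetilde{M}^0(d, g) + Z(d)\right).
\]
For fixed $g$, these are $\mathcal{N}$ sums with random signs and coefficients of absolute value at most $1$. Hoeffding's inequality, a union bound and (\ref{eCount}) yield
\[
\EE_\omega \max_Z |\Sigma(\YY, Z, h^\omega g)| \ll \sqrt{|\YY| \log (2\mathcal{N})} \ll_k t \, |\YY| \, y_1^{-1/4}.
\]
Haar measure is invariant under $g \mapsto h^\omega g$, and each $d$ lies in at most $t^{k + 1}$ pairs $(I, \YY)$. Therefore
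\begin{align}
\label{eMean}
\int_{F_S} \Phi(g) \, dg \ll_k D \Lambda^{k + 2} \exp(-\Lambda^3/4) = o(D).
\end{align}

For $\gamma \in \Gamma_S$, let $\phi(\gamma)$ be the minimum of $\Phi(g)$ over all $g$ that map to a conjugate of $\gamma$. The function $\Phi$ factors through a finite quotient of $F_S$, so $\phi$ is a class function on a finite quotient of $\Gamma_S$. The surjection $F_S \rightarrow \Gamma_S$ preserves Haar measure. By the Chebotarev density theorem we conclude that
\[
\limsup_{X \rightarrow \infty} \frac{1}{\pi(X)} \sum_{2D < p \leq X} \phi(\mathrm{Frob}_p) \leq \int_{\Gamma_S} \phi(\gamma) \, d\gamma \leq \int_{F_S} \Phi(g) \, dg.
\]
Together with (\ref{eMean}) this proves the proposition, and with it Theorems \ref{tBil} and \ref{tMain}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CL} H. Cohen and H.W. Lenstra, Jr. Heuristics on class groups of number fields. In \emph{Number theory, Noordwijkerhout 1983}, Lecture Notes in Math. 1068, 33--62. Springer, 1984.
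\bibitem{CohnLag} H. Cohn and J.C. Lagarias. On the existence of fields governing the $2$-invariants of the classgroup of $\Q(\sqrt{dp})$ as $p$ varies. \emph{Math. Comp.} 41:711--730, 1983.
\bibitem{Davenport} H. Davenport. \emph{Multiplicative number theory}, third edition. Springer, 2000.
\bibitem{FK} \'E. Fouvry and J. Kl\"uners. On the $4$-rank of class groups of quadratic number fields. \emph{Invent. Math.} 167:455--513, 2007.
\bibitem{FW} E. Friedman and L.C. Washington. On the distribution of divisor class groups of curves over a finite field. In \emph{Th\'eorie des nombres (Quebec, 1987)}, 227--239. De Gruyter, 1989.
\bibitem{Gerth1} F. Gerth III. The $4$-class ranks of quadratic fields. \emph{Invent. Math.} 77:489--515, 1984.
\bibitem{Gerth2} F. Gerth III. Extension of conjectures of Cohen and Lenstra. \emph{Exposition. Math.} 5:181--184, 1987.
\bibitem{HB} D.R. Heath-Brown. The size of Selmer groups for the congruent number problem, II. \emph{Invent. Math.} 118:331--370, 1994.
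\bibitem{Koch} H. Koch. \emph{Galois theory of $p$-extensions}. Springer, 2002.
\bibitem{Koymans} P. Koymans. The $16$-rank of $\Q(\sqrt{-p})$. \emph{Algebra Number Theory} 14:37--65, 2020.
\bibitem{KM1} P. Koymans and D. Milovic. On the $16$-rank of class groups of $\Q(\sqrt{-2p})$ for primes $p \equiv 1 \bmod 4$. \emph{Int. Math. Res. Not.} 2019(23):7406--7427.
\bibitem{KM2} P. Koymans and D. Milovic. Joint distribution of spins. arXiv:1809.09597.
\bibitem{Milovic} D. Milovic. On the $16$-rank of class groups of $\Q(\sqrt{-8p})$ for $p \equiv -1 \bmod 4$. \emph{Geom. Funct. Anal.} 27:973--1016, 2017.
\bibitem{Morishita} M. Morishita. Analogies between knots and primes, $3$-manifolds and number rings. arXiv:0904.3399.
\bibitem{Piccolo} M. Piccolo. On the $16$-rank of class groups of $\Q(\sqrt{-3p})$ for primes $p$ congruent to $1$ modulo $4$. arXiv:2106.04309.
\bibitem{Redei} L. R\'edei. Arithmetischer Beweis des Satzes \"uber die Anzahl der durch vier teilbaren Invarianten der absoluten Klassengruppe im quadratischen Zahlk\"orper. \emph{J. Reine Angew. Math.} 171:55--60, 1934.
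\bibitem{Smith1} A. Smith. Governing fields and statistics for $4$-Selmer groups and $8$-class groups. arXiv:1607.07860.
\bibitem{Smith2} A. Smith. $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. arXiv:1702.02325.
\bibitem{Smith3} A. Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II. arXiv:2207.05674 and arXiv:2207.05143.
\bibitem{Ste} P. Stevenhagen. \emph{Class groups and governing fields}. PhD thesis, University of California, Berkeley, 1988.
\bibitem{Wood} M.M. Wood. Random integral matrices and the Cohen--Lenstra heuristics. \emph{Amer. J. Math.} 141:383--398, 2019.
\end{thebibliography}

\end{document}
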